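\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\iu}{\mathrm i}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\sy}[1]{\mathsf{#1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}

\title{On the low Mach number limit of the unforced non-isentropic\\
Euler equations in a periodic box}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
M\'etivier and Schochet [J.\ Differential Equations, 187:106--183, 2003] formally
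derived averaged equations for the low Mach number limit of a non-isentropic gas in a
periodic box with ill-prepared data. They proved generic convergence in one space
dimension and for finite-dimensional truncations, but not for the full Euler equations
in several dimensions. We prove it for the ideal gas in every dimension $d\ge2$, for a
dense $G_\delta$ set of initial data in $H^s$, $s>d/2+1$. The action of every acoustic
mode is conserved in the limit. The flow is compared with a filtered flow, in which the
sound waves are replaced by a potential built from their initial actions. The main step
is to show that generic filtered flows never meet a crossing of acoustic frequencies.
For this we lift the filtered equations to a Hilbert cube on which a Liouville
inequality holds.
\end{abstract}

\section{Introduction}

A gas at small Mach number $\eps$ carries sound waves with frequencies of size $1/\eps$
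on top of a slow, nearly incompressible motion. The limit $\eps\to0$ is well understood
when the initial data contain almost no sound \cite{KM,Sch86}, and for isentropic flow
in a periodic box \cite{Sch94}. For general data with entropy variations of size one,
M\'etivier \& Schochet \cite{MS01} proved bounds that are uniform in $\eps$. They also
proved convergence in the whole space, where the sound escapes to infinity. Alazard
\cite{Al} extended this to exterior domains.

In a periodic box the sound stays. Its frequencies depend on the entropy and hence on
the solution, and the waves exert a mean force on the slow motion. M\'etivier \& Schochet
\cite{MS03} formally derived the averaged equations that should hold for generic data.
They proved generic convergence for a class of ordinary differential equations, which
includes certain Fourier truncations, and for the Euler equations in one dimension.
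Formal asymptotics for viscous flow were given in \cite{BDGL}. In several dimensions
the obstacle is that the frequencies may cross or become resonant as time goes on.
Bresch, Desjardins \& Grenier \cite{BDG} studied this formally, with the aim of
discarding such solutions by arguments of codimension and measure. To our knowledge the
justification of the averaged equations for $d\ge2$ has remained open; see
\cite{Sch05} for a survey.

Our starting point is the idea behind the modified Boris method of Xiao \& Qin \cite{XQ}
and its analysis by Lubich \& Shi \cite{LS}. There, the gyration of a charged particle
is removed from the initial velocity. Its effect is retained through the potential
$\mu^0|B|$, the product of the initial action and the position-dependent frequency, and
the filtered motion is then compared with the true one. Such potentials also occur for
stiff mechanical systems \cite{Bo}. For a gas the potential is $\sum_jI_j^0\omega_j$,
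with one term for each acoustic mode. We study the filtered problem with finitely many
terms as a dynamical system in its own right. Its extra force is discontinuous at
crossings. It is, however, bounded and independent of the velocity, and so it should not
compress phase volume. Most of the work goes into giving this statement a meaning in an
infinite-dimensional phase space.

{\it The aim of this paper is to prove that, for generic initial data and in every
dimension $d\ge2$, the periodic Euler flow of an ideal gas converges to the solution of
the averaged equations on every time interval on which it is uniformly bounded. The
equations are not perturbed: genericity refers to the initial data alone.}

Section~\ref{sec:main} gives the setting and the main result, Theorem~\ref{thm:main}.
In Section~\ref{sec:avg} we prove convergence to filtered flows with finitely many modes
that satisfy a nondegeneracy condition. In Section~\ref{sec:gen} we show that this
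condition holds generically. Section~\ref{sec:proof} combines the two results by a
category argument.

\section{Averaged equations and the convergence theorem}\label{sec:main}

\subsection{Setting}

Let $d\ge2$, let $s>d/2+1$ be an integer, and let $\T^d=(\R/2\pi\mathbb Z)^d$ with
normalized measure. We write $\|\cdot\|_k$ for the norm of $H^k(\T^d)$. Consider an ideal
gas with adiabatic exponent $\gamma>1$, velocity $v$, pressure $\e^{\gamma\eps q}$,
entropy $\gamma\log\kappa$ and density $\e^{\eps q}/\kappa$. The scaled Euler equations are
\begin{equation}\label{euler}
\begin{aligned}
\partial_tq+v\cdot\nabla q+\eps^{-1}\dv v&=0,\\
\partial_tv+v\cdot\nabla v+\eps^{-1}\kappa\,\e^{(\gamma-1)\eps q}\,\nabla q&=0,\\
\partial_t\kappa+v\cdot\nabla\kappa&=0.
\end{aligned}
\end{equation}
The initial data $\theta=(\kappa^0,q^0,v^0)$, with $\kappa^0>0$, range over an open set
$\mathcal O\subset H^s$. We fix $T>0$ such that, for some constants $\eps_0,C_*>0$ and
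all $\theta\in\mathcal O$ and $0<\eps\le\eps_0$, the solution exists in $C([0,T];H^s)$ and
\begin{equation}\label{unif}
\|(\kappa^\eps,q^\eps,v^\eps)(t)\|_s\le C_*,\qquad \kappa^\eps\ge1/C_*,\qquad 0\le t\le T.
\end{equation}
By \cite[Theorem 1.1]{MS01}, such a $T$ exists whenever $(\log\kappa^0,q^0,v^0)$ is
bounded in $H^s$ on $\mathcal O$.

\subsection{Averaged equations of M\'etivier \& Schochet \cite{MS03}}

On functions of mean zero, the operator $A_\kappa=-\dv(\kappa\nabla\,\cdot\,)$ has
eigenvalues $\lambda_j=\omega_j^2$ with $0<\omega_1\le\omega_2\le\dots$ and real
orthonormal eigenfunctions $\phi_j$. By the min-max principle, $\omega_j\asymp j^{1/d}$
with constants depending only on $\min\kappa$ and $\max\kappa$. We put
\[
w_j=\frac{\kappa\nabla\phi_j}{\omega_j},\qquad g_j=\frac{|\nabla\phi_j|^2}{2\omega_j}.
\]
Let $P_\kappa v=v-\kappa\nabla\psi$, where $\dv(\kappa\nabla\psi)=\dv v$. This is the
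orthogonal projection onto divergence-free fields in $L^2(\dd x/\kappa)$, and
$\mathbb P=P_1$ is the Leray projection. The acoustic operator
$\mathcal L_\kappa(q,v)=(\dv v,\kappa\nabla q)$ is skew-adjoint for the norm
$|(q,v)|_\kappa^2=\int(q^2+|v|^2/\kappa)$. We have the orthogonal expansion
\begin{equation}\label{expand}
(q,v)=\Bigl(\int q,\ P_\kappa v\Bigr)+\sum_{j\ge1}(a_j\phi_j,\ b_jw_j),\qquad
a_j=\int q\,\phi_j,\quad b_j=\frac1{\omega_j}\int v\cdot\nabla\phi_j .
\end{equation}
The first term lies in the kernel of $\mathcal L_\kappa$, and the $j$th mode belongs to
the eigenvalues $\pm\iu\omega_j$. The \emph{action} of this mode is
\[
I_j=\frac{a_j^2+b_j^2}{2\omega_j}.
\]
It does not depend on the choice of eigenfunctions if $\omega_j$ is simple. Let $I_j^0$
be the actions of the initial data. The averaged equations are
\begin{equation}\label{avg}
\partial_t\kappa+u\cdot\nabla\kappa=0,\qquad
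\kappa^{-1}(\partial_tu+u\cdot\nabla u)+\nabla\pi=G\,\nabla\kappa,\qquad \dv u=0,
\end{equation}
with
\begin{equation}\label{G}
G=\sum_{j\ge1}I_j^0\,g_j(\kappa),
\end{equation}
and they start from the filtered initial values
\begin{equation}\label{init}
\kappa(0)=\kappa^0,\qquad u(0)=P_{\kappa^0}v^0 .
\end{equation}
The function $G$ is the variational derivative of the potential
$\sum_jI_j^0\omega_j(\kappa)$; see \eqref{pert}. By a \emph{solution} of
\eqref{avg}--\eqref{G} we mean a pair $(\kappa,u)$ with $\kappa>0$ that is continuous in
$L^2$ and locally bounded in $H^s$, and for which $\omega_j(\kappa(t))$ is simple at all
times whenever $I_j^0\ne0$. The series \eqref{G} then converges in $H^s$ by
Lemma~\ref{lem:ell}.

\subsection{Convergence for generic initial data}

\begin{theorem}\label{thm:main}
Under condition \eqref{unif} there is a dense $G_\delta$ set $\mathcal R\subset\mathcal O$
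such that the following holds for every $\theta\in\mathcal R$.
\begin{itemize}
\item[(a)] The problem \eqref{avg}--\eqref{init} has a unique solution $(\kappa,u)$ on
$[0,T]$. All frequencies $\omega_j(\kappa(t))$ are simple for $0\le t\le T$.
\item[(b)] The solutions of \eqref{euler} with data $\theta$, or with any data
$\theta^\eps\to\theta$ in $H^s$, satisfy
\[
(\kappa^\eps,P_{\kappa^\eps}v^\eps)\to(\kappa,u)\quad\text{in }C([0,T];H^{s'})
\text{ for all }s'<s
\]
as $\eps\to0$, and $v^\eps\wto u$ weakly in $L^2(0,T;H^s)$.
\item[(c)] For every $j$, their actions $I_j^\eps(t)$ tend to $I_j^0$ uniformly on $[0,T]$.
\end{itemize}
\end{theorem}

The proof is completed in Section~\ref{sec:proof}.

\begin{remark}
The whole family converges, not only a subsequence. There is no smallness assumption and
no restriction on the number of excited modes. Genericity is meant in the sense of
Baire. We do not obtain a rate of convergence, nor convergence for almost all data with
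respect to a given measure.
\end{remark}

The proof uses the following nondegeneracy condition. Put
$\Omega_{jkl}=\omega_j+\omega_k-\omega_l$. A state $(\kappa,u)$ is called
\emph{$n$-regular} if
\begin{equation}\label{regular}
\begin{aligned}
&\omega_1(\kappa),\dots,\omega_n(\kappa)\text{ are simple, and}\\
&\dd\Omega_{jkl}(\kappa)[u\cdot\nabla\kappa]\ne0\ \text{ for all }j,k,l\le n
\text{ with }\Omega_{jkl}(\kappa)=0 .
\end{aligned}
\end{equation}
This is an open condition in $H^s$. A solution is \emph{regular} if all its states are
$n$-regular for all $n$. Thus a regular solution meets no crossing and passes through
three-wave resonances with nonzero speed.

\section{Averaging along regular solutions}\label{sec:avg}

The result of this section is the following.

\begin{theorem}\label{thm:finite}
Let $\theta_*\in\mathcal O$ have only finitely many nonzero actions, and suppose that
\eqref{avg}--\eqref{init} has a regular solution $(\kappa_*,u_*)$ on $[0,T']$, where
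$0<T'\le T$. If $\eps\to0$ and $\theta^\eps\to\theta_*$ along any sequence, then the
conclusions (b) and (c) of Theorem~\ref{thm:main} hold on $[0,T']$ with limit
$(\kappa_*,u_*)$.
\end{theorem}

\subsection{Estimates for the averaged equations}

We regard $\curl w$ as the antisymmetric matrix $(\partial_iw_j-\partial_jw_i)$.

\begin{lemma}\label{lem:ell}
For integers $k\ge1$ and vector fields $w\in H^{k-1}$,
\begin{equation}\label{divcurl}
\|w\|_k\le C\bigl(\|\dv w\|_{k-1}+\|\curl(w/\kappa)\|_{k-1}
+\|\kappa\|_{\max(k,s)}\|w\|_{k-1}\bigr),
\end{equation}
where $C$ depends only on $k$, $\min\kappa$ and $\|\kappa\|_{\max(k-1,s)}$. With constants
depending on $\min\kappa$ and $\|\kappa\|_s$, the projection $P_\kappa$ is bounded on
$H^s$, and
\begin{equation}\label{modes}
\begin{gathered}
\|\phi_j\|_s+\|w_j\|_s\le C\omega_j^s,\qquad \|g_j\|_0\le C\omega_j^{s+1},\qquad
\|g_j\|_s\le C\omega_j^{2s+1},\\
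\textstyle\sum_j\omega_j^{2s+1}I_j\le C\|(q,v)\|_s^2 .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
We have $\curl w=\kappa\curl(w/\kappa)+\kappa^{-1}\nabla\kappa\wedge w$, and
$H^{\max(k,s)-1}$ acts on $H^{k-1}$ by multiplication. So \eqref{divcurl} follows from
the div-curl estimate with constant coefficients. Applied to $v-P_\kappa v$ for
$k=1,\dots,s$, it gives the bound for $P_\kappa$. The first bound in \eqref{modes}
follows in the same way from $\dv w_j=-\omega_j\phi_j$ and
$\omega_jw_j/\kappa=\nabla\phi_j$. The next two follow from
$g_j=\omega_j|w_j|^2/(2\kappa^2)$. The sum equals $\frac12|\mathcal L_\kappa^s(q,v)|_\kappa^2$.
\end{proof}

Let $\mathcal K$ be the open set of positive functions in $C(\T^d)$. On $\mathcal K$ the
$\omega_j$ are continuous, and $P_\kappa$ is analytic as an operator on $L^2$. By
perturbation theory \cite[Chapter VII]{Kato}, the spectral subspace of an isolated finite
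group of eigenvalues has, locally, an orthonormal basis that is analytic in $\kappa$ with
values in $H^1$. For a simple eigenvalue, differentiation in a direction $f$ gives
$(A_\kappa-\lambda_j)\dd\phi_j[f]=\dv(f\nabla\phi_j)+\dd\lambda_j[f]\phi_j$. If
$\kappa\in H^s$, then $\nabla\phi_j$ is bounded, and hence
\begin{equation}\label{pert}
\dd\omega_j[f]=\int fg_j,\qquad \|\dd\phi_j[f]\|_1\le C\|f\|_0,\qquad
\int\dd\phi_j[f]=\int\phi_j\,\dd\phi_j[f]=0 .
\end{equation}
Here $C$ also depends on $j$ and on the distance of $\lambda_j$ from the other eigenvalues.

\begin{lemma}\label{lem:avg}
Let $(\kappa,u)$ be a solution of \eqref{avg}--\eqref{G} with $I_j^0=0$ for $j>N$, along
which $\omega_1,\dots,\omega_N$ are simple.
\begin{itemize}
\item[(a)] Let $\sigma>s$ be an integer and $\tau<\infty$. If the solution lies in
$C([0,\tau);H^\sigma)$ and is bounded in $H^s$, then it has a limit in $H^\sigma$ as
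$t\to\tau$.
\item[(b)] Let the solution be defined on $[0,T']$. Let $(\tilde\kappa,\tilde u)$ be a
solution on $[0,T']$ with actions $\tilde I_j^0$, with $H^s$ norm at most $R$ and with
$\tilde\kappa\ge1/R$. If
\[
\Delta=\|(\tilde\kappa-\kappa,\tilde u-u)(0)\|_0+\sum_jj^{(s+1)/d}\,|\tilde I_j^0-I_j^0|
\]
is sufficiently small, then $\|(\tilde\kappa-\kappa,\tilde u-u)(t)\|_0\le C\Delta$ on
$[0,T']$. The threshold and $C$ depend only on $R$ and on the first solution.
\end{itemize}
\end{lemma}

\begin{proof}
(a) With $D_t=\partial_t+u\cdot\nabla$ we have $D_t\kappa=0$ and $D_tu=F_1+F_2$, where
\[
F_1=(1-P_\kappa)(u\cdot\nabla u),\qquad F_2=P_\kappa(\kappa G\nabla\kappa).
\]
Here $\dv F_1=\tr(\nabla u)^2$, $\curl(F_1/\kappa)=0$, $\dv F_2=0$ and
$\curl(F_2/\kappa)=\nabla G\wedge\nabla\kappa$. Put $y_k=\|(\kappa,u)\|_k$. We apply
\eqref{divcurl} to $w_1,\dots,w_N,F_1,F_2$ and use the tame product estimate. This gives
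$\|D_tu\|_s\le C(y_s)$, and $\|D_tu\|_k\le C(y_{k-1})(1+y_k)$ for $k>s$.

We recall from \cite[Chapter 3]{BCD} that if $k\ge s$, if $u$ and $D_tf$ are bounded in
$H^k$ on $[0,\tau)$ and if $f(0)\in H^k$, then $f\in C([0,\tau];H^k)$ and
\[
\tfrac{\dd}{\dd t}\|f\|_k\le C(\|u\|_s\|f\|_k+\|u\|_k\|f\|_s)+\|D_tf\|_k .
\]
Gronwall's inequality on compact subintervals bounds $y_{s+1},\dots,y_\sigma$ in turn on
$[0,\tau)$. The continuity statement then gives the limit.

(b) Write $\kappa'=\tilde\kappa-\kappa$ and $u'=\tilde u-u$. Then
$\tilde D_t\kappa'=-u'\cdot\nabla\kappa$ and, up to a gradient,
\[
\tilde\kappa^{-1}\tilde D_tu'=-\tilde\kappa^{-1}u'\cdot\nabla u
-(\tilde\kappa^{-1}-\kappa^{-1})D_tu+(\tilde G-G)\nabla\tilde\kappa-\kappa'\nabla G .
\]
As long as $\|\kappa'\|_0$ is small, $\kappa'$ is uniformly small by interpolation. The
first $N$ eigenvalues are then uniformly simple on the segment from $\kappa$ to
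$\tilde\kappa$, and \eqref{modes}, \eqref{pert} give
$\|\tilde G-G\|_0\le C(\|\kappa'\|_0+\Delta)$. Hence
$E=\int(\kappa'^2+|u'|^2/\tilde\kappa)$ satisfies $\dot E\le C(E+\Delta^2)$. Gronwall's
inequality and continuity in $t$ finish the proof.
\end{proof}

\subsection{Limit equations for the actions}

\begin{proposition}\label{prop:limit}
Let $\eps\to0$ along a sequence, with data $\theta^\eps\to\theta$ in $\mathcal O$.
\begin{itemize}
\item[(a)] Along a subsequence, the convergences in Theorem~\ref{thm:main}(b) hold with
some limit $(\kappa,u)$. It satisfies \eqref{init}, and \eqref{avg} with some
$G^*\in L^\infty(0,T;H^s)$ in place of $G$.
\item[(b)] Let $\omega_1(\kappa(t)),\dots,\omega_N(\kappa(t))$ be simple on a compact
interval $J$. Along a further subsequence, $I_1^\eps,\dots,I_N^\eps$ and
$h^\eps=\sum_{j>N}\omega_j^\eps I_j^\eps$ converge uniformly on $J$. The limits
$I_1,\dots,I_N,h$ are Lipschitz continuous, and
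\begin{equation}\label{Gstar}
\Bigl\|G^*-\sum_{j\le N}I_jg_j\Bigr\|_{L^1}\le Ch\qquad\text{a.e.\ on }J.
\end{equation}
\item[(c)] Suppose in addition that $\Omega_{jkl}(\kappa(t))\ne0$ for almost all
$t\in J$, all $j,k\le N$ and all $l$. Then $|\dot h|+\sum_{j\le N}|\dot I_j|\le Ch$
a.e.\ on $J$.
\end{itemize}
\end{proposition}

\begin{proof}
We use the conservative variables $r=(\e^{\eps q}-1)/\eps$ and $m=\e^{\eps q}v$, and
often omit the superscript $\eps$. Since $U=(r,m)$ differs from $(q,v)$ by $O(\eps)$ in
$H^s$, we may compute the expansion \eqref{expand} and the actions from $U$. With
remainders in $H^{s-1}$,
\begin{equation}\label{cons}
\begin{gathered}
\partial_tr+\eps^{-1}\dv m=0,\qquad \partial_t\kappa+m\cdot\nabla\kappa=O(\eps),\\
\partial_tm+\eps^{-1}\kappa\nabla r+\dv(m\otimes m)+\tfrac{\gamma-1}2\kappa\nabla r^2=O(\eps).
\end{gathered}
\end{equation}
The mean $\bar r$ of $r$ is constant. So is the energy
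\[
\int\frac{(1+\eps r)|v|^2}{2\kappa}
+\frac{(1+\eps r)^\gamma-1-\gamma\eps r}{\gamma(\gamma-1)\eps^2}
=\tfrac12|U|_\kappa^2+O(\eps).
\]
We write $m=u^\eps+\kappa\nabla\psi$ with $u^\eps=P_\kappa m$, and $U=U_0+U_{\rm a}$ with
$U_0=(\bar r,u^\eps)$.

Oscillatory terms are treated by one observation. Let $\zeta^\eps(t)$ be bounded scalar
functions with $\eps\dot\zeta^\eps=\iu\nu^\eps\zeta^\eps+O(\eps)$, and let
$\nu^\eps\to\nu$ and $\kappa^\eps\to\kappa$ uniformly. Then
$\eps\partial_t(\zeta^\eps U)=(\iu\nu^\eps-\mathcal L_{\kappa^\eps})\zeta^\eps U+O(\eps)$.
Therefore every weak limit $Y$ of $\zeta^\eps U$ in $L^2_tH^s_x$ satisfies
\begin{equation}\label{eigen}
\mathcal L_{\kappa(t)}Y(t)=\iu\nu(t)Y(t)\qquad\text{for almost all }t.
\end{equation}

(a) By \eqref{euler}, $(\partial_t+v\cdot\nabla)(v/\kappa)$ is a gradient. So
$\kappa^\eps$ and $\mathbb P(v^\eps/\kappa^\eps)$ are bounded in $H^s$, with time
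derivatives bounded in $H^{s-1}$. Since $P_\kappa v=P_\kappa(\kappa\,\mathbb P(v/\kappa))$,
the Arzel\`a--Ascoli theorem and interpolation give the strong convergence. From
\eqref{eigen} with $\zeta^\eps=1$ we get $U_{\rm a}\wto0$, and so $v^\eps\wto u$. In
\[
m\cdot\nabla(m/\kappa)=u^\eps\cdot\nabla(u^\eps/\kappa)
+\kappa\nabla\psi\cdot\nabla(u^\eps/\kappa)+u^\eps\cdot\nabla\nabla\psi
+\tfrac12\kappa\nabla|\nabla\psi|^2
\]
the two middle terms tend weakly to zero. This proves (a), with $G^*$ a weak limit of
$\frac12|\nabla\psi|^2$.

(b) For small $\eps$ the first $N$ eigenvalues of $A_{\kappa^\eps}$ are uniformly simple
on $J$. We choose their eigenfunctions continuously in $t$ and convergent as $\eps\to0$.
By Lemma~\ref{lem:ell} and interpolation, they converge in $C^2(\T^d)$, uniformly on $J$.
For $j\le N$, \eqref{cons} gives
\begin{align*}
\dot a_j&=\frac{\omega_jb_j}\eps+\int r\dot\phi_j,\\
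\frac{\dd}{\dd t}(\omega_jb_j)&=-\frac{\omega_j^2a_j}\eps
+\int\bigl(m\otimes m:\nabla^2\phi_j+m\cdot\nabla\dot\phi_j\bigr)
-\frac{\gamma-1}2\,\omega_j^2\int r^2\phi_j+O(\eps).
\end{align*}
The singular terms cancel in the derivative of the action:
\begin{equation}\label{Idot}
\begin{aligned}
\dot I_j^\eps={}&\frac{a_j}{\omega_j}\int r\dot\phi_j
+\frac{b_j}{\omega_j^2}\int\bigl(m\otimes m:\nabla^2\phi_j+m\cdot\nabla\dot\phi_j\bigr)\\
&-\frac{\gamma-1}2\,b_j\int r^2\phi_j-\frac{\dot\omega_j}{2\omega_j^2}(a_j^2+3b_j^2)+O(\eps).
\end{aligned}
\end{equation}
Thus the $I_j^\eps$ are uniformly Lipschitz, and a subsequence converges uniformly. By
conservation of energy $h^\eps$ converges uniformly too, and in the limit
\begin{equation}\label{energy}
h+\sum_{j\le N}\omega_jI_j+\int\frac{|u|^2}{2\kappa}=\text{const}.
\end{equation}
In particular $h$ is Lipschitz.

The amplitudes $c_j=a_j-\iu b_j$ satisfy $\eps\dot c_j=\iu\omega_jc_j+O(\eps)$. Let $U_j$
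be the $j$th mode of $U$. The projections onto $U_0,\dots,U_N$ converge in operator norm
on $L^2$, uniformly on $J$. The equation for $c_j$, and \eqref{eigen} with
$\zeta^\eps=c_j$, therefore give
\begin{equation}\label{two}
c_j\wto0,\qquad c_j^2\wto0,\qquad c_j(U_{\rm a}-U_j)\wto0\qquad(j\le N).
\end{equation}
Write $\psi=\sum_{j\le N}b_j\phi_j/\omega_j+\psi_{\rm h}$. By \eqref{two} all mixed terms
in $|\nabla\psi|^2$ tend weakly to zero, and $b_j^2\wto\omega_jI_j$. Since
$\frac12\int\kappa|\nabla\psi_{\rm h}|^2\le h^\eps$, we obtain \eqref{Gstar}.

(c) In \eqref{Idot} we may compute $\dot\phi_j$ and $\dot\omega_j$ from \eqref{pert} with
$f=-m\cdot\nabla\kappa$. Then
\[
\dot I_j^\eps=a_jQ(U,U)+b_jQ'(U,U)+O(\eps),
\]
where $Q,Q'$ are symmetric bilinear forms that are bounded on $L^2$ and converge in norm,
uniformly on $J$. Put $U_{\rm l}=U_1+\dots+U_N$ and $U_{\rm h}=U_{\rm a}-U_{\rm l}$. We
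split
\[
Q(U,U)=Q(U_0,U_0)+2Q(U_0,U_{\rm a}-U_j)+2Q(U_0,U_j)
+Q(U_{\rm l},2U_{\rm a}-U_{\rm l})+Q(U_{\rm h},U_{\rm h}),
\]
and likewise $Q'$. The contributions of the first two terms tend weakly to zero by
\eqref{two}.

In the third term, the integrals containing $\dot\phi_j$ vanish. This follows from
\eqref{pert}, $\dv u^\eps=0$ and $\dv w_j=-\omega_j\phi_j$. With
$\omega_j'=-\int g_j\,u^\eps\cdot\nabla\kappa$, an integration by parts gives
$\int u^\eps\otimes w_j:\nabla^2\phi_j=\omega_j'$. So the third terms of $Q$ and $Q'$
together contribute
\[
\frac{\omega_j'}{2\omega_j^2}(b_j^2-a_j^2)-(\gamma-1)\,\bar r\,a_jb_j ,
\]
which tends weakly to zero because $c_j^2$ does.

For the fourth term we use \eqref{eigen} with $\zeta^\eps=c_jc_k$ and
$\zeta^\eps=c_j\bar c_k$, $k\le N$. For almost all $t$, neither $\omega_j+\omega_k$ nor
$|\omega_j-\omega_k|$ is one of the frequencies $\omega_l$. For the difference, note that
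$\omega_j-\omega_k=\omega_l$ would imply $l\le N$ and $\Omega_{klj}=0$. Hence
$\zeta^\eps U_{\rm a}\wto0$, and the fourth term does not contribute in the limit.

The fifth term is $O(h^\eps)$. We conclude that $|\dot I_j|\le Ch$. Finally, by (a) the
derivative of the kinetic energy in \eqref{energy} is $\int G^*u\cdot\nabla\kappa$, and
$\dot\omega_j=-\int g_j\,u\cdot\nabla\kappa$. Therefore
\[
\dot h=-\sum_{j\le N}\omega_j\dot I_j-\int\Bigl(G^*-\sum_{j\le N}I_jg_j\Bigr)u\cdot\nabla\kappa ,
\]
and \eqref{Gstar} gives $|\dot h|\le Ch$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:finite}}

Choose $N\ge1$ with $I_j^0=0$ for $j>N$. It suffices to identify the limit along a
subsequence as in Proposition~\ref{prop:limit}(a). Consider the property
\begin{equation}\label{P}
(\kappa,u)(t)=(\kappa_*,u_*)(t),\qquad I_j^\eps(t)\to I_j^0\ \ (j\le N),\qquad h^\eps(t)\to0 .
\end{equation}
It holds at $t=0$. Let $t_0$ be the supremum of all $t\le T'$ such that it holds on $[0,t]$.

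By continuity, $(\kappa,u)(t_0)=(\kappa_*,u_*)(t_0)$. This state is $n$-regular, where we
choose $n\ge N$ with $\omega_{n+1}>2\omega_N$ at $t_0$. The curve $\kappa(t)$ is $C^1$ in
$\mathcal K$, with derivative $-u\cdot\nabla\kappa$. By \eqref{regular}, $t_0$ has a
compact interval $J$ as a neighbourhood in $[0,T']$ on which $\omega_1,\dots,\omega_n$ are
simple and $\Omega_{jkl}\ne0$ for $t\ne t_0$, $j,k\le N$ and all $l$.

Any limits in Proposition~\ref{prop:limit}(b) are continuous, so they satisfy
$I_j(t_0)=I_j^0$ and $h(t_0)=0$. By part (c) and Gronwall's inequality, $h=0$ and
$I_j=I_j^0$ on $J$. By \eqref{Gstar}, $(\kappa,u)$ solves \eqref{avg}--\eqref{G} on $J$,
and by Lemma~\ref{lem:avg}(b) it equals $(\kappa_*,u_*)$ there. So \eqref{P} holds on $J$,
and hence on $[0,T']$.

Proposition~\ref{prop:limit}(b) with $J=[0,T']$ shows that the convergence in \eqref{P}
is uniform. For $j>N$ we have $I_j^\eps\le h^\eps/\omega_j^\eps\to0$. \qed

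\section{Generic solutions of the averaged equations are regular}\label{sec:gen}

In this section we fix $N\ge1$ and numbers $I_1^0,\dots,I_N^0\ge0$, and put $I_j^0=0$ for
$j>N$. We also fix an integer $\sigma>s+d$ with $\sigma\ge\sigma_0$, where
$\sigma_0=\sigma_0(d)$ is specified in Section~\ref{subsec:para}. The phase space is
\[
\mathcal X=\{(\kappa,u)\in H^\sigma:\ \kappa>0,\ \dv u=0\}.
\]

\begin{theorem}\label{thm:gen}
For a residual set of initial states in $\mathcal X$, the equations
\eqref{avg}--\eqref{G} have a regular solution in $C([0,\tau);\mathcal X)$ with
$0<\tau\le\infty$, which is unbounded in $H^s$ if $\tau<\infty$.
\end{theorem}

We deduce this from a local statement, in which the state $x_*$ may lie on a crossing of
any multiplicity.

\begin{proposition}\label{prop:local}
For every $x_*=(\kappa_*,u_*)\in\mathcal X$ there are $\delta>0$ and a neighbourhood of
$x_*$ in which the states that have a regular solution in $C([0,\delta);\mathcal X)$ are
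dense.
\end{proposition}

In finite dimensions, almost all trajectories of a volume-preserving flow with bounded
speed avoid a set of codimension two; see Aizenman \cite{Ai}. We verify the codimension
in Section~\ref{subsec:thin} and construct a substitute for the volume in
Sections~\ref{subsec:lag}--\ref{subsec:lift}.

\subsection{Crossings and degenerate resonances}\label{subsec:thin}

Call a subset of $\mathcal K$ \emph{thin} if it is covered by the zero sets of countably
many analytic submersions from open subsets of $\mathcal K$ to $\R^2$. Since $\mathcal K$
is separable, a set is thin if it is thin near each of its points.

Multiple eigenvalues have codimension two under Arnold's transversality hypothesis
\cite{CdV}. This hypothesis can fail; see \cite{GK} for a study of the Laplace--Beltrami
operator. At points where it fails we use the second variation.

\begin{lemma}\label{lem:thin}
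The following subsets of $\mathcal K\cap H^\sigma$ are thin:
\begin{itemize}
\item[(a)] the set where $A_\kappa$ has a multiple eigenvalue;
\item[(b)] the set where the spectrum is simple and $\Omega_{jkl}=0$,
$\dd\Omega_{jkl}=0$ for some $j,k,l$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{The second variation.} Let $\phi_a(\kappa)$ be an analytic orthonormal basis for an
isolated group of eigenvalues, and $M_{ab}=\int\kappa\nabla\phi_a\cdot\nabla\phi_b$.
Consider a point $\kappa\in H^\sigma$ at which $M$ is $\lambda$ times the identity. There
$\kappa$ and the $\phi_a$ are $C^3$. Let $\Pi$ be the projection onto the eigenspace.
Differentiating twice and using $\int\phi_a^2=1$, we find
\[
\dd^2M_{aa}[f,f]=2\int f\,\nabla\phi_a\cdot\nabla\varphi
+4\int f\,\nabla\phi_a\cdot\nabla\Pi\,\dd\phi_a[f],
\]
where $\varphi=(1-\Pi)\dd\phi_a[f]$ solves
$(A_\kappa-\lambda)\varphi=(1-\Pi)\dv(f\nabla\phi_a)$.

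Take $f_n=\chi\cos(n\xi\cdot x)$ with smooth $\chi$ and $0\ne\xi\in\mathbb Z^d$. Since
$f_n\wto0$ and $\Pi$ has finite rank, the second integral tends to zero. So does
$\dd M_{aa}[f_n]=\int f_n|\nabla\phi_a|^2$. Put
\[
\tilde\varphi_n=-\frac{\chi\,\xi\cdot\nabla\phi_a}{n\kappa|\xi|^2}\,\sin(n\xi\cdot x).
\]
Up to $O(1/n)$, the field $\kappa\nabla\tilde\varphi_n+f_n\nabla\phi_a$ is
$\cos(n\xi\cdot x)$ times a fixed $C^1$ field orthogonal to $\xi$. Its divergence thus
tends to zero in $H^{-1}$. It follows that $\varphi-\tilde\varphi_n\to0$ in $H^1$, and
\begin{equation}\label{hess}
\dd^2M_{aa}[f_n,f_n]\to-\int\chi^2\,\frac{(\xi\cdot\nabla\phi_a)^2}{\kappa|\xi|^2}.
\end{equation}

We apply this to $F=M_{11}-M_{22}$ at a multiple eigenvalue, and to $F=\Omega_{jkl}$ at a
resonance of simple eigenvalues. In both cases
\[
\dd^2F[f_n,f_n]\to-\int\chi^2\,\frac{\xi^\top B\,\xi}{\kappa|\xi|^2},\qquad
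B=\sum_a\mu_a\nabla\phi_a\otimes\nabla\phi_a ,
\]
with weights $\mu=(1,-1)$ and $\mu=\frac12(\omega_j^{-1},\omega_k^{-1},-\omega_l^{-1})$,
respectively.

We claim that $B\not\equiv0$. We have
\[
\dv(\kappa B)=-\tfrac12\nabla\sum_a\mu_a\lambda_a\phi_a^2+\tfrac12\kappa\nabla\tr B,\qquad
A_\kappa\sum_a\mu_a\phi_a^2=2\sum_a\mu_a\lambda_a\phi_a^2-2\kappa\tr B .
\]
If $B\equiv0$, the first identity shows that $\sum\mu_a\lambda_a\phi_a^2$ is constant.
Integrating the second, we see that the constant is zero, and then that
$\sum\mu_a\phi_a^2\equiv\sum\mu_a$. In the first case we get $\phi_1^2=\phi_2^2$, so one
of the eigenfunctions $\phi_1\pm\phi_2$ vanishes on an open set. This is impossible by
unique continuation \cite{Ar}. In the second case $\phi_j$ and $\phi_k$ vanish at any
zero of $\phi_l$, and so $\sum\mu_a=0$. But $\sum\mu_a>0$ because $\omega_l>\omega_j$.

Now choose $\xi$ and a ball on which $\xi^\top B\xi\ne0$, and three functions $\chi$ with
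disjoint supports in this ball. By polarization, the corresponding $3\times3$ matrix of
$\dd^2F$ tends to an invertible diagonal matrix. Hence $\dd^2F$ has rank at least three.

\emph{Proof of (b).} Near a given point of the set for fixed $j,k,l$, use the submersion
$(\dd F[f_1],\dd F[f_2])$, where $f_1,f_2$ are such that the functionals
$\dd^2F[f_i,\cdot\,]$ are independent at that point.

\emph{Proof of (a).} It suffices to treat the set where a given group of at least two
consecutive eigenvalues coincide and differ from all others. Locally $M$ is scalar on
this set, so $F_1=M_{11}-M_{22}$ and $F_2=2M_{12}$ vanish there. We split the set into
three parts according to the rank of $(\dd F_1,\dd F_2)$. Where the rank is two, we use
the submersion $(F_1,F_2)$.

Let $\kappa_0$ be a point of smaller rank. A constant rotation of $(\phi_1,\phi_2)$
rotates $(F_1,F_2)$ by twice the angle, so we may assume $\dd F_1(\kappa_0)=0$. Since
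$\dd^2F_1(\kappa_0)$ has rank at least three, there are
$f_1,f_2\in\ker\dd F_2(\kappa_0)$ with independent $\dd^2F_1(\kappa_0)[f_i,\cdot\,]$. For
the part of rank zero we use $(\dd F_1[f_1],\dd F_1[f_2])$. For the part of rank one we
choose $f_0$ with $\dd F_2(\kappa_0)[f_0]=1$ and use the two minors
\[
\dd F_1[f_i]\,\dd F_2[f_0]-\dd F_1[f_0]\,\dd F_2[f_i],\qquad i=1,2 .
\]
They vanish on that part, and their differentials at $\kappa_0$ are
$\dd^2F_1(\kappa_0)[f_i,\cdot\,]$.
\end{proof}

\subsection{Lagrangian form of the averaged equations}\label{subsec:lag}

Following Ebin \& Marsden \cite{EM}, we write \eqref{avg} as an ordinary differential
equation in $H^\sigma$. We recall from there that composition with $H^\sigma$
diffeomorphisms, and their inversion, are continuous operations in $H^\sigma$.

We use unconstrained variables $z=(\zeta,V,K)\in H^\sigma(\T^d;\R^{2d+1})$ near
$z_*=(0,u_*/\kappa_*,\kappa_*)$. They determine a state in $\mathcal X$, continuously, by
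\begin{equation}\label{state}
\eta=\mathrm{id}+\zeta,\qquad\kappa=K\circ\eta^{-1},\qquad
u=P_\kappa(\kappa\,V\circ\eta^{-1})=\kappa\,(V\circ\eta^{-1}-\nabla\psi).
\end{equation}
The point $z=(0,u/\kappa,\kappa)$ gives back $(\kappa,u)$. The map $z\mapsto\kappa$ is
$C^1$ with values in $\mathcal K$, and its differential has dense range, as one sees by
varying $K$. We write $\nabla_\eta=(D\eta)^{-\top}\nabla$, and $\dv_\eta$, $\curl_\eta$
accordingly.

Choose $N'\ge N$ with $\omega_{N'}(\kappa_*)<\omega_{N'+1}(\kappa_*)$. After composition
with $\eta$, the eigenvalue problem is that of the two forms
\[
\int K\,\nabla_\eta\Phi\cdot\nabla_\eta\Phi'\,\det D\eta,\qquad\int\Phi\,\Phi'\det D\eta ,
\]
which are analytic in $(\zeta,K)$. So the spectral subspace of
$\lambda_1,\dots,\lambda_{N'}$ has a basis $\Phi_1,\dots,\Phi_{N'}$ that is orthonormal
for the second form and analytic in $(\zeta,K)$ with values in $H^1$. Let $M=(M_{ab})$ be
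the matrix of the first form in this basis, and put
\begin{gather*}
\Psi_a=\nabla_\eta\Phi_a,\qquad W=u\circ\eta,\qquad
F_0=-\Bigl(\mathbb P\sum_i\partial_i\psi\,\nabla u_i\Bigr)\circ\eta,\\
F_{ab}=\Bigl(\mathbb P\bigl[\bigl((\Psi_a\cdot\Psi_b)\circ\eta^{-1}\bigr)\nabla\kappa\bigr]\Bigr)\circ\eta .
\end{gather*}
Where the lowest $N$ eigenvalues of $M$ are simple, with eigenprojections $p_j(M)$, let
\[
\Gamma(M)=\sum_{j\le N}\frac{I_j^0}{2\sqrt{\lambda_j}}\,p_j(M).
\]
This matrix is smooth on its domain. It is bounded for real $z$ near $z_*$, up to the
crossings. We consider
\begin{equation}\label{ode}
\dot z=X_0(z)+\sum_{a,b}\Gamma_{ab}(M(z))\,X_{ab}(z),\qquad
X_0=(W,F_0,0),\quad X_{ab}=(0,F_{ab},0).
\end{equation}
By \eqref{state} and the identity
$D_t\nabla\psi=\nabla D_t\psi-\sum_i\partial_i\psi\nabla u_i$, a solution of \eqref{ode}
satisfies $D_t\kappa=0$, and $D_t(u/\kappa)=G\nabla\kappa$ up to a gradient. It thus
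yields a solution of \eqref{avg}--\eqref{G}. Since $M$ does not depend on $V$,
\begin{equation}\label{vertical}
\dd M(z)[X_{ab}(z)]=0 .
\end{equation}

\begin{lemma}\label{lem:hol}
The map $z\mapsto Z=(M,\Phi_a,\Psi_a,W,F_0,F_{ab})$ extends to a bounded holomorphic map
from a ball $\mathcal B$ around $z_*$ in complex $H^\sigma$ to $H^\sigma$. On
$\mathcal B$ it satisfies
\begin{equation}\label{system}
\begin{aligned}
\nabla M&=0,&\nabla_\eta\Phi_a&=\Psi_a,\\
\dv_\eta(K\Psi_a)&=-\textstyle\sum_bM_{ab}\Phi_b,\quad&\curl_\eta\Psi_a&=0,\\
\dv_\eta W&=0,&\curl_\eta(W/K)&=\curl_\eta V,\\
\dv_\eta F_0&=0,&\curl_\eta F_0&=\textstyle\sum_i\nabla_\eta W_i\wedge\nabla_\eta(V_i-W_i/K),\\
\dv_\eta F_{ab}&=0,&\curl_\eta F_{ab}&=\nabla_\eta(\Psi_a\cdot\Psi_b)\wedge\nabla_\eta K .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
For real $z$ the equations follow from the definitions, and $Z\in H^\sigma$ by
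\eqref{divcurl} and composition with $\eta$. For $1\le k\le\sigma$, the operator
\[
\mathcal D(z):H^k\to H^{k-1}\times H^{k-1}\times\R^d,\qquad
F\mapsto\Bigl(\dv_\eta F,\ \curl_\eta F,\ \int F\Bigr),
\]
is analytic in $z$. At $z_*$ it has a bounded left inverse $\mathcal E$, so that
$(\mathcal E\mathcal D(z))^{-1}\mathcal E$ is an analytic left inverse near $z_*$. Hence
a field $F(z)\in H^k$ is analytic with values in $H^k$ as soon as $F$, $\dv_\eta F$ and
$\curl_\eta F$ are analytic with values in $H^{k-1}$.

The fields $\Psi_a$ are analytic in $L^2$. So is $W$, by the Lax--Milgram lemma for
$\psi\circ\eta$. Induction on $k$ in \eqref{system} shows that $\Phi_a,\Psi_a,W$ are
analytic in $H^\sigma$. The same two steps then apply to $F_0$ and $F_{ab}$. The
equations persist for complex $z$ by the identity theorem.
\end{proof}

If $\omega_1,\dots,\omega_N$ are simple at $x_*$, then the right-hand side of \eqref{ode}
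is smooth near $z_*$. Picard's theorem gives local solutions that depend continuously on
the initial state. They are unique by Lemma~\ref{lem:avg}(b) and time reversal. Thus
\eqref{avg}--\eqref{G} define a \emph{continuous local flow} on the open subset of
$\mathcal X$ where $\omega_1,\dots,\omega_N$ are simple.

\subsection{Paralinearization}\label{subsec:para}

Let $L=4d$, $\mathbb S=\T^d\times S^{d-1}$ and $\Lambda=(1-\Delta_{\mathbb S})^{1/2}$. A
\emph{symbol} of order $\mu\in\{-1,0,1\}$ is a sum $\sy a=\sum_{j=0}^{L-1}\sy a_j(x,\xi)$
of matrix-valued functions, where $\sy a_j$ is positively homogeneous of degree $\mu-j$
in $\xi$. It is \emph{real} if $\overline{\sy a(x,\xi)}=\sy a(x,-\xi)$. With a large
integer $r_0>L+d$, we put
\[
|\sy a|_r^2=\sum_j\|\Lambda^{r_0+r-j}\sy a_j\|_{L^2(\mathbb S)}^2,\qquad
(\sy a\#\sy b)_j=\sum_{j_1+j_2+|\nu|=j}\frac{(-\iu)^{|\nu|}}{\nu!}\,
\partial_\xi^\nu\sy a_{j_1}\,\partial_x^\nu\sy b_{j_2}\quad(j<L).
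\]
The product $\#$ is associative and preserves real symbols. Since $j_1+|\nu|\le j$ and
$j_2+|\nu|\le j$, the tame product estimate on $\mathbb S$ gives
\begin{equation}\label{tame}
|\sy a\#\sy b|_r\le C\bigl(|\sy a|_r|\sy b|_0+|\sy a|_0|\sy b|_r\bigr),\qquad r=0,L .
\end{equation}
For a square symbol $\sy b$ of order zero with small $|\sy b|_0$, the Neumann series then
gives a $\#$-inverse of $1+\sy b$, and
\begin{equation}\label{inverse}
|(1+\sy b)^{-1}-1|_r\le C|\sy b|_r,\qquad r=0,L .
\end{equation}

With a smooth cutoff $\chi_0$ that equals $1$ near $0$ and vanishes on $[\frac14,\infty)$,
the paradifferential operator with symbol $\sy a$ is
\[
T_{\sy a}f=\sum_{l\in\mathbb Z^d}\ \sum_{0\ne\xi\in\mathbb Z^d}
\chi_0(|l|/|\xi|)\,\hat{\sy a}(l,\xi)\,\hat f(\xi)\,\e^{\iu(l+\xi)\cdot x}.
\]
Real symbols give real operators, and $T_1f=f-\int f$. We use three facts from Bony's
calculus \cite{Bony}; see \cite[Chapters 5 and 6]{Me} and, for the torus, \cite{AM}. If
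$r_0$ is large enough, depending only on $d$, then for symbols of orders $\mu,\mu'$ and
every $k$,
\begin{align}
\|T_{\sy a}f\|_{k-\mu}&\le C_k|\sy a|_0\|f\|_k,\label{P1}\\
\|(T_{\sy a}T_{\sy b}-T_{\sy a\#\sy b})f\|_{k-\mu-\mu'+L}&\le C_k|\sy a|_0|\sy b|_0\|f\|_k .\label{P2}
\end{align}
The number $r_0$ does not depend on $k$, because $|l+\xi|\asymp|\xi|$ in the sum. Third,
for a polynomial map $\mathcal F$ and $k\ge L+d$,
\begin{equation}\label{P3}
f\mapsto\mathcal F(f)-T_{\mathcal F'(f)}f\quad
\text{maps bounded sets of $H^k$ to bounded sets of $H^{k+L}$.}
\end{equation}
We fix such an $r_0$ and put $\sigma_0=r_0+L+1$.

\begin{lemma}\label{lem:para}
Let $X$ be one of the fields $X_0,X_{ab}$. After shrinking $\mathcal B$, we have
\[
X(z)=T_{\ell(z)}z+R(z),\qquad |\ell(z)|_L+\|R(z)\|_{\sigma+L}\le C,\qquad z\in\mathcal B .
\]
The symbol $\ell(z)$ has order zero, is holomorphic in $z$ for the norm $|\cdot|_L$, and
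is real for real $z$.
\end{lemma}

\begin{proof}
After multiplication by powers of $\det D\eta$ and $K$, \eqref{system} is a polynomial
system in $(z,Z,\nabla z,\nabla Z)$, and these arguments are bounded in $H^{\sigma-1}$.
By \eqref{P3}, $T_{\sy p}Z+T_{\sy q}z$ is bounded in $H^{\sigma-1+L}$. Here $\sy p(z)$ and
$\sy q(z)$ are the first-order symbols of the linearizations with respect to $Z$ and $z$.
They are holomorphic for $|\cdot|_L$ because $\sigma-1\ge r_0+L$.

With the unknowns ordered as in $Z$, the leading component $\sy p_0(z_*)$ is block
triangular. Up to nonzero factors, its diagonal blocks are the symbols of $\nabla$ and of
$(\dv,\curl)$. So it is injective for $\xi\ne0$. Let
$\sy r=\sy p_0(z_*)^*/|\xi|^2$. For $z$ near $z_*$, the square symbol $\sy r\#\sy p$ has
an invertible leading component. It is therefore $\#$-invertible, since symbols with
vanishing leading component are nilpotent. We apply first $T_{\sy r}$ and then
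$T_{(\sy r\#\sy p)^{-1}}$. By \eqref{P1} and \eqref{P2},
\[
Z+T_{(\sy r\#\sy p)^{-1}\#(\sy r\#\sy q)}\,z\quad\text{is bounded in }H^{\sigma+L}.
\]
The components of $X$ are components of $Z$ or zero, so the lemma follows.
\end{proof}

\subsection{Lifting to a Hilbert cube}\label{subsec:lift}

A vector field distorts a product measure by a bounded amount if it is sufficiently much
smoother than a typical sample. This principle goes back to Cameron--Martin and to
Ramer \cite{Ra}; see \cite{Tz} for its use in Hamiltonian equations. Our fields are not
smoothing, because of the term $T_\ell z$. We absorb this term into an auxiliary symbol,
which is randomized as well. The symbol is an infinite product of factors of increasing
frequency, and its motion is distributed over the factors with smoothing operators as in
Nash--Moser iterations. Measures that are quasi-invariant under a smoother subgroup were
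constructed on diffeomorphism groups, by other means, by Shavgulidze \cite{Sh}.

Let $\mathbb B$ be the open ball of radius $2$ in complex $\ell^\infty$, and let $\iota$
stand for one of the indices $0$ and $ab$.

\begin{lemma}\label{lem:lift}
There are a real neighbourhood $O$ of $z_*$ in $H^\sigma$ and a summable sequence
$\beta_i>0$ with the following property. For every $\bar z\in O$ there are holomorphic
maps $\Xi:\mathbb B\to\mathcal B$ and $Y_\iota:\mathbb B\to\ell^\infty$, real for real
arguments, such that:
\begin{itemize}
\item[(a)] $\Xi(0)=\bar z$ and $\dd\Xi(\alpha)[Y_\iota(\alpha)]=X_\iota(\Xi(\alpha))$.
\item[(b)] The components of $Y_\iota$ satisfy $|Y_{\iota,i}|\le\beta_i$ on $\mathbb B$.
\item[(c)] The maps $\Xi$ and $Y_{\iota,i}$ are continuous for the product topology. So
is a subfamily of the partial derivatives $\partial_i\Xi$ that spans a dense subspace of
$H^\sigma$ at every point.
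\end{itemize}
\end{lemma}

\begin{proof}
All symbols in this proof are square of size $2d+1$ and of order zero, and we omit the
sign $\#$.

\emph{The map $\Xi$.} For $k\ge0$ let $S_k$ be the spectral projection of $\Lambda$ onto
$[1,2^k]$, acting on each component of a symbol. It preserves real symbols, and its rank
is at most $C2^{k(2d-1)}$. Moreover,
\begin{equation}\label{smoothing}
|S_k\sy a|_L\le2^{kL}|\sy a|_0,\qquad
2^{kL}|(1-S_k)\sy a|_0\le|(1-S_k)\sy a|_L\le|\sy a|_L .
\end{equation}
Let $(\sy f_{kl})_l$ be a basis of real symbols of the range of $S_k$, orthonormal for
$|\cdot|_0$. Let $(e_n)_{n\ge1}$ be an orthonormal basis of $H^\sigma$ consisting of real
trigonometric monomials, ordered by frequency. The frequency of $e_n$ is then of size
$n^{1/d}$ for large $n$. We split the coordinates of $\alpha$ into two families
$(\alpha_n)$ and $(\alpha_{kl})$. With a small constant $\rho>0$, we put
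\begin{gather*}
y=\bar z+\rho\sum_nn^{-2}\alpha_ne_n,\qquad
\sy b_k=\rho\,2^{-kd}\sum_l\alpha_{kl}\sy f_{kl},\\
\sy a^{(k)}=(1+\sy b_0)(1+\sy b_1)\cdots(1+\sy b_k).
\end{gather*}
On $\mathbb B$ we have $|\sy b_k|_0\le\rho_k:=C\rho\,2^{-k/2}$. Hence $\sy a^{(k)}$
converges in $|\cdot|_0$, uniformly on $\mathbb B$, to a symbol $\sy a$ with
$|\sy a-1|_0\le C\rho$. We define
\[
\Xi(\alpha)=\Op(\sy a)\,y,\qquad\Op(\sy a)=\mathrm{Id}+T_{\sy a-1}.
\]
We fix $\rho$ and $O$ so small that $\Xi$ takes values in $\mathcal B$, that
\eqref{inverse} applies to each $\sy b_k$, and that $T_{\sy a-1}$ has norm at most
$\frac12$ on $H^\sigma$ and on $H^{\sigma+L}$. By uniform convergence, $y$, $\sy a$ and
$\Xi$ are holomorphic, and continuous for the product topology. The derivatives
$\partial\Xi/\partial\alpha_n=\rho n^{-2}\Op(\sy a)e_n$ have the properties stated in (c).

\emph{Motion of the symbol.} Fix $X=X_\iota$ and $\alpha\in\mathbb B$. Let $\ell$ and $R$
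be given by Lemma~\ref{lem:para} at $z=\Xi(\alpha)$. We define $Y_\iota(\alpha)$ by
prescribing the derivatives $\dot{\sy b}_k$ and $\dot y$ along it. Starting from
$\sy e_0=\ell$, we set
\begin{equation}\label{recursion}
\sy h_k=\sy e_k(1+\sy b_k),\qquad\dot{\sy b}_k=S_k\sy h_k,\qquad
\sy e_{k+1}=(1+\sy b_k)^{-1}(\sy h_k-S_k\sy h_k).
\end{equation}
Thus $\dot{\sy b}_k=\sy e_k(1+\sy b_k)-(1+\sy b_k)\sy e_{k+1}$, and the product rule
telescopes to
\begin{equation}\label{telescope}
\dot{\sy a}^{(k)}=\ell\,\sy a^{(k)}-\sy a^{(k)}\sy e_{k+1}.
\end{equation}
Let $m_k=\max\bigl(|\sy e_k|_L,\,2^{(k-1)L}|\sy e_k|_0\bigr)$. Since
$|\sy b_k|_L\le2^{kL}\rho_k$, \eqref{tame} gives
\[
|\sy h_k|_L\le|\sy e_k|_L+C\rho_k\bigl(|\sy e_k|_L+2^{kL}|\sy e_k|_0\bigr)\le(1+C\rho_k)\,m_k .
\]
By \eqref{smoothing}, both $|\sy h_k-S_k\sy h_k|_L$ and $2^{kL}|\sy h_k-S_k\sy h_k|_0$ are
at most $|\sy h_k|_L$. With \eqref{tame} and \eqref{inverse} this gives
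$m_{k+1}\le(1+C\rho_k)|\sy h_k|_L$. As $\sum\rho_k<\infty$, the $m_k$ are bounded.
Consequently,
\begin{equation}\label{bdot}
|\sy e_k|_0+|\dot{\sy b}_k|_0\le C2^{-kL},\qquad
|\dot\alpha_{kl}|\le C2^{k(d-L)}=C2^{-3kd}.
\end{equation}
Uniform convergence of holomorphic maps implies convergence of their derivatives. So
\eqref{telescope} yields $\dot{\sy a}=\ell\sy a$.

\emph{Motion of $y$.} We define
\[
\dot y=\Op(\sy a)^{-1}\bigl(X(z)-T_{\ell\sy a}\,y\bigr)
=\Op(\sy a)^{-1}\bigl(R+(T_\ell\Op(\sy a)-T_{\ell\sy a})\,y\bigr).
\]
Then $\dd\Xi[Y_\iota]=T_{\dot{\sy a}}y+\Op(\sy a)\dot y=X(z)$, which is (a). Since
$T_\ell$ annihilates constants, $T_\ell\Op(\sy a)=T_\ell T_{\sy a}$. By
Lemma~\ref{lem:para} and \eqref{P2}, $\dot y$ is therefore bounded in $H^{\sigma+L}$, and
\begin{equation}\label{ydot}
|\dot\alpha_n|\le Cn^{2-L/d}=Cn^{-2}.
\end{equation}
The bounds \eqref{bdot} and \eqref{ydot} are summable over all coordinates, and they are
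uniform in $\alpha\in\mathbb B$ and $\bar z\in O$. This is (b). By construction, each
component of $Y_\iota$ is holomorphic, real for real $\alpha$, and continuous for the
product topology. By (b), $Y_\iota$ is holomorphic with values in $\ell^\infty$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:local}}

Fix $\bar z\in O$. For real $\alpha\in\mathbb B$ we write $\kappa(\alpha)$ and $M(\alpha)$
for the values at $\Xi(\alpha)$. Where $\omega_1,\dots,\omega_N$ are simple, we consider
\begin{equation}\label{lifted}
\dot\alpha=Y_0(\alpha)+\sum_{a,b}\Gamma_{ab}(M(\alpha))\,Y_{ab}(\alpha).
\end{equation}
By Lemma~\ref{lem:lift}(a), $\Xi$ maps its solutions to solutions of \eqref{ode}. Since
$\Gamma$ is bounded, we may multiply the $\beta_i$ by a constant so that
$|Y_{0,i}|+\sum|\Gamma_{ab}||Y_{ab,i}|\le\beta_i$. We put $\delta=1/(2\max\beta_i)$, which
does not depend on $\bar z$, and
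\[
\mathcal Q=\prod_i[-1,1],\qquad\mathcal Q'=\prod_i[-1-\delta\beta_i,\,1+\delta\beta_i].
\]
These cubes carry the product topology and the uniform product probability measures
$\mathbf P$ and $\mathbf P'$.

For $\alpha\in\mathcal Q$ let $[0,\tau(\alpha))$ be the interval of existence of the
solution $\alpha(t)$ within $[0,\delta)$. We set $\tau(\alpha)=0$ if \eqref{lifted} is
undefined at $\alpha$. The solution stays in $\mathcal Q'$ and extends to a Lipschitz
curve on $[0,\tau(\alpha)]$. If $\tau(\alpha)<\delta$, then $A_\kappa$ has a multiple
eigenvalue at its endpoint.

\emph{A Liouville inequality.} We claim that for $t<\delta$ and every open set
$E\subset\mathcal Q'$,
\begin{equation}\label{liouville}
\mathbf P\{\alpha:\ t<\tau(\alpha),\ \alpha(t)\in E\}\le C\,\mathbf P'(E).
\end{equation}
First replace $\Gamma$ by $\tilde\Gamma=\chi\Gamma$, where $\chi$ is a smooth function of
$M$ with $0\le\chi\le1$ and with compact support in the domain of $\Gamma$. The resulting
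field $\tilde Y$ is Lipschitz on $\mathcal Q'$ for the norm of $\ell^\infty$. Let $\Pi_n$
be the projection onto the first $n$ coordinates. The divergence of $\Pi_n\tilde Y$ in
these coordinates is
\[
\sum_{i\le n}\Bigl(\partial_iY_{0,i}+\sum_{a,b}\tilde\Gamma_{ab}\,\partial_iY_{ab,i}\Bigr)
+\sum_{a,b}\dd(\tilde\Gamma_{ab}\circ M)[\Pi_nY_{ab}].
\]
Cauchy's estimate gives $|\partial_iY_{\iota,i}|\le2\beta_i$ on $\mathcal Q'$. So the
first sum is bounded independently of $n$ and $\chi$. By \eqref{vertical} and
Lemma~\ref{lem:lift}(a), we have $\dd(\tilde\Gamma_{ab}\circ M)[Y_{ab}]=0$. So the second
sum is at most $C_\chi\sup_{i>n}\beta_i$, which is less than $1$ for large $n$.

We apply Liouville's formula in the first $n$ coordinates, with the others fixed, and then
Fubini's theorem. The image of $\mathbf P$ under the time-$t$ flow of $\Pi_n\tilde Y$ is
thus at most $\e^{C\delta}\prod_i(1+\delta\beta_i)\,\mathbf P'$, with $C$ independent of
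$\chi$. By Gronwall's inequality these flows converge to that of $\tilde Y$. By Fatou's
lemma, the bound carries over to the limit on open sets. Finally we let the sets
$\{\chi=1\}$ increase and exhaust the compact subsets of the domain of $\Gamma$. This
proves \eqref{liouville}.

\emph{Tubes.} Let $g$ be an analytic submersion from an open subset of $\mathcal K$ to
$\R^c$, with $c=1$ or $2$, and let $\hat g(\alpha)=g(\kappa(\alpha))$. Every point of
$\mathcal Q'$ at which $\hat g$ is defined has an open neighbourhood $E$ with
\begin{equation}\label{tube}
\mathbf P'\bigl(E\cap\{|\hat g|<r\}\bigr)\le C_Er^c,\qquad r>0 .
\end{equation}
Indeed, the differential of $z\mapsto\kappa$ has dense range. By Lemma~\ref{lem:lift}(c)
there are thus $c$ coordinates in which the Jacobian matrix of $\hat g$ is invertible at
the given point and continuous for the product topology. Take for $E$ a small box. Then
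$\hat g$ is uniformly bi-Lipschitz on the slices of $E$ in these $c$ coordinates, and
Fubini's theorem gives \eqref{tube}.

We use the countably many submersions with $c=2$ from Lemma~\ref{lem:thin}. For $c=1$ we
use the functions $\Omega_{jkl}$, on the open sets where the three frequencies are simple
and $\dd\Omega_{jkl}\ne0$. For each $g$ we cover the domain of $\hat g$ by countably many
sets $E$. Since $\mathbf P\le C\mathbf P'$, \eqref{tube} shows that $\tau(\alpha)>0$
almost surely. We integrate \eqref{liouville} over $t$ and use \eqref{tube} and Fatou's
lemma. For almost every $\alpha$ and all pairs $(g,E)$, this gives
\begin{equation}\label{sojourn}
\liminf_{r\to0}\ r^{-c}\,\bigl|\{t<\tau(\alpha):\ \alpha(t)\in E,\ |\hat g(\alpha(t))|<r\}\bigr|<\infty .
\end{equation}

\emph{Conclusion.} Take such an $\alpha$ with $\tau(\alpha)>0$, and suppose that
$\hat g(\alpha(t_0))=0$ for some $t_0\in[0,\tau(\alpha)]$. Choose $E$ containing
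$\alpha(t_0)$. Since $\hat g(\alpha(t))$ is Lipschitz near $t_0$, the set of times in
\eqref{sojourn} has measure at least a constant times $r$. This is impossible for $c=2$.
So the trajectory, including its endpoint, avoids both sets of Lemma~\ref{lem:thin}. In
particular $\tau(\alpha)=\delta$, and all eigenvalues stay simple.

For $c=1$ and $t_0<\delta$, a vanishing derivative of $\hat g(\alpha(t))$ at $t_0$ would
make the lower limit in \eqref{sojourn} infinite. So every resonance is passed with
nonzero speed. Hence almost every $\alpha\in\mathcal Q$ gives a regular solution on
$[0,\delta)$.

Every neighbourhood of $0$ in $\mathcal Q$ has positive measure, and $\Xi$ is continuous
with $\Xi(0)=\bar z$. Taking $\bar z=(0,u/\kappa,\kappa)$ for any $(\kappa,u)$ near $x_*$,
we obtain the proposition. \qed

\subsection{Proof of Theorem~\ref{thm:gen}}

For $n\ge N$ let $\tau_n(x)\in[0,\infty]$ be the forward existence time of the local flow
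restricted to the open set of $n$-regular states. We set $\tau_n=0$ outside this set. The
function $\tau_n$ is lower semicontinuous on the Baire space $\mathcal X$. It is
therefore continuous at every point of a residual set.

Let $x$ be a point of continuity with $\tau_n(x)<\infty$. Suppose that either
$\tau_n(x)=0$, or the solution $x(t)$ is bounded in $H^s$ on $[0,\tau_n(x))$. In the first
case put $x_*=x$. In the second case let $x_*\in\mathcal X$ be the limit given by
Lemma~\ref{lem:avg}(a). Take $\delta$ and a neighbourhood of $x_*$ from
Proposition~\ref{prop:local}. In the first case put $t=0$. In the second case choose
$t<\tau_n(x)$ with $t>\tau_n(x)-\delta/2$ such that $x(t)$ lies in the neighbourhood.

There are states converging to $x(t)$ whose solutions are regular on $[0,\delta)$. Flowing
them back by the time $t$, we obtain $x_k\to x$ with
\[
\tau_n(x_k)\ge t+\delta>\tau_n(x)+\delta/2 .
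\]
This contradicts continuity at $x$.

Now let $x$ be a point of continuity of all $\tau_n$. Then each $\tau_n(x)$ is positive,
and it is either infinite or a time at which the $H^s$ norm becomes unbounded. Since
$\tau_n\le\tau_N$, all $\tau_n(x)$ are equal to $\tau=\tau_N(x)$. The solution is regular
on $[0,\tau)$. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $\mathcal G$ be the set of data in $\mathcal O$ that have finitely many nonzero
actions and for which \eqref{avg}--\eqref{init} has a regular solution on $[0,T]$.

We first show that $\mathcal G$ is dense. Any element of $\mathcal O$ can be approximated
by data in $H^\sigma$. By Theorem~\ref{thm:gen}, applied with any actions, we may also
assume that $A_{\kappa^0}$ has simple spectrum. By \eqref{modes} with $\sigma$ in place of
$s$, we have $|a_j|+|b_j|\le C\omega_j^{-\sigma}$. Since $\sigma>s+d$, the expansion
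\eqref{expand} converges in $H^s$. We may therefore truncate it after $N$ modes, with
actions $I_1^0,\dots,I_N^0$.

For these actions, we approximate $(\kappa^0,P_{\kappa^0}v^0)$ in $\mathcal X$ by a state
$(\tilde\kappa,\tilde u)$ from the residual set of Theorem~\ref{thm:gen}. We rebuild the
data from \eqref{expand}, using the same mean, the field $\tilde u$, the eigenfunctions of
$A_{\tilde\kappa}$, and the coefficients $a_j,b_j$ multiplied by
$(\omega_j(\tilde\kappa)/\omega_j(\kappa^0))^{1/2}$. The actions are unchanged. With
suitable signs, $\phi_j$ and $w_j$ change little in $L^2$ and stay bounded in $H^\sigma$.
So the new data are close to the old ones in $H^s$.

The new data have a regular solution on $[0,\tau)$. Suppose that $\tau\le T$. By
Theorem~\ref{thm:finite}, on every $[0,T']$ with $T'<\tau$ this solution is the limit of
$(\kappa^\eps,P_{\kappa^\eps}v^\eps)$. By \eqref{unif} it is then bounded in $H^s$ on
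$[0,\tau)$, which Theorem~\ref{thm:gen} excludes. Hence $\tau>T$, and $\mathcal G$ is dense.

Now let $\theta_*\in\mathcal G$, with solution $(\kappa_*,u_*)$, and let $n\ge1$. There
are an open neighbourhood $\mathcal U(\theta_*,n)\subset\mathcal O$ of $\theta_*$ and
numbers $\eps_*,\delta_*>0$ such that the following holds for all data in this
neighbourhood, all $\eps<\eps_*$ and all $t\in[0,T]$.
\begin{itemize}
\item[(i)] $\|(\kappa^\eps-\kappa_*,\,P_{\kappa^\eps}v^\eps-u_*)(t)\|_0\le1/n$.
\item[(ii)] For $j\le n$ we have $(\omega_{j+1}-\omega_j)(\kappa^\eps(t))\ge\delta_*$ and
$|I_j^\eps(t)-I_j^\eps(0)|\le1/n$.
\item[(iii)] Every solution of \eqref{avg}--\eqref{init} on $[0,T]$ with $H^s$ norm at
most $n$ and with $\kappa\ge1/n$ stays within $1/n$ of $(\kappa_*,u_*)$ in $L^2$.
\end{itemize}
If (i) or (ii) failed, there would be sequences $\eps\to0$ and $\theta^\eps\to\theta_*$
that contradict Theorem~\ref{thm:finite}. Property (iii) follows from
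Lemma~\ref{lem:avg}(b). Indeed, $\Delta\to0$ as the data tend to $\theta_*$, because each
action is continuous at $\theta_*$ and $\sum_jj^{(2s+1)/d}I_j^0$ is bounded by
\eqref{modes}.

By Baire's theorem,
\[
\mathcal R=\bigcap_{n\ge1}\ \bigcup_{\theta_*\in\mathcal G}\mathcal U(\theta_*,n)
\]
is a dense $G_\delta$ subset of $\mathcal O$. Let $\theta\in\mathcal R$ and
$\theta^\eps\to\theta$. For each $n$, the data $\theta$ and $\theta^\eps$ lie in a common
set $\mathcal U(\theta_*,n)$ when $\eps$ is small. By (i), the family
$(\kappa^\eps,P_{\kappa^\eps}v^\eps)$ is Cauchy in $C([0,T];L^2)$. Let $(\kappa,u)$ be its
limit. Proposition~\ref{prop:limit}(a) then gives statement (b) of the theorem. By (ii),
all frequencies of $\kappa(t)$ are simple on $[0,T]$, and statement (c) holds.

Proposition~\ref{prop:limit}(b) now applies on $[0,T]$ for every $N$. With \eqref{modes}
it gives
\[
\Bigl\|G^*-\sum_{j\le N}I_j^0g_j\Bigr\|_{L^1}\le CN^{-2s/d}\qquad\text{a.e.\ on }[0,T].
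\]
Letting $N\to\infty$, we see that $(\kappa,u)$ solves \eqref{avg}--\eqref{init}. By (iii),
any two solutions differ by at most $2/n$ for all large $n$. This proves (a) and completes
the proof of Theorem~\ref{thm:main}. \qed

\end{document}
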